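\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Pro}[1]{\mathbf{Pr}\left[\,#1\,\right]}
\newcommand{\Ex}[1]{\mathbf{E}\left[\,#1\,\right]}
\newcommand{\ind}[1]{\mathbf{1}\left(#1\right)}
\newcommand{\ce}{\mathrm{e}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Uniform Hashing Is Not Exactly Optimal:\\
A Counterexample to Ullman's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study open addressing, in which each ball draws a permutation of $M$ bins
from a fixed distribution and is placed in the first vacant bin of that
permutation. Ullman conjectured in 1972 that the uniform distribution minimizes
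the expected total number of probes, and Yao proved in 1985 that this holds
asymptotically at every fixed load below one. Our main result is that the
conjecture itself is false: for every large $M$ there is a distribution that
fills the table with $\Omega(M)$ fewer probes than the uniform one. We also show
that the uniform distribution is exactly optimal for the geometric mean of the
expected numbers of collisions.
\end{abstract}

\section{Introduction}

Suppose that balls are placed one after another into $M$ bins, each of which can
hold one ball. Every ball independently draws a permutation of the bins from a
distribution $\mu$, probes the bins in that order, and stays in the first vacant
one. We call $\mu$ a \emph{scheme}. This is the classical model of
open-addressing hash tables~\cite[Section~6.4]{K98}. Let $C'_j(\mu)$ be the
expected number of probes made by a ball when $j$ bins are occupied, and let
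\[
   C_N(\mu)=\frac1N\sum_{j=0}^{N-1}C'_j(\mu),
\]
which is the expected cost of retrieving one of $N$ stored balls. The benchmark
is \emph{uniform hashing}~\cite{P57}, where $\mu$ is the uniform distribution.
For this scheme $C'_j=(M+1)/(M-j+1)$, so its retrieval cost is
\[
   C^*_N=\frac{M+1}{N}\,\bigl(H_{M+1}-H_{M-N+1}\bigr),
\]
where $H_j$ denotes the $j$th harmonic number.

Ullman~\cite{U72} asked whether any scheme does better. He showed that a single
insertion can be cheaper than under uniform hashing, but only if some earlier
insertion is more expensive, and he conjectured that
\begin{equation}\label{eq:ullman}
   C_N(\mu)\geq C^*_N\qquad\text{for every scheme $\mu$ and all $N\leq M$.}
\end{equation}
Yao~\cite{Y85} proved an asymptotic version: for fixed $\alpha\in(0,1)$ and
$N\sim\alpha M$, every scheme has
$C_N(\mu)\geq\frac1\alpha\ln\frac1{1-\alpha}-o(1)$.
Knuth~\cite[Section~6.4]{K98} calls~\eqref{eq:ullman} the strong form of
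Ullman's conjecture. To our knowledge it has remained open. Our main result
refutes it, by a margin that does not vanish as $M\to\infty$.

\begin{thm}[Counterexample]\label{thm:main}
   There is a constant $c>0$ with the following property. For every integer
   $s\geq0$ and all sufficiently large $M$, there is a scheme $\mu$ on $M$ bins
   such that
   \[
      C_N(\mu)\leq C^*_N-\frac{c}{(s+1)^{6/5}}
      \qquad\text{for all $M-s\leq N\leq M$.}
   \]
   In particular, some scheme has $C_M(\mu)\leq C^*_M-c$.
\end{thm}

\begin{rem}{\rm
   Theorem~\ref{thm:main} concerns full and almost full tables, so it is
   consistent with Yao's theorem. The constant $c$ is very small and $M$ must be
   very large, and the scheme is not meant for practical use. We do not decide
   whether~\eqref{eq:ullman} can also fail at a fixed load $\alpha<1$, or whether
   the saving can be unbounded.
}\end{rem}

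Our second result gives a sense in which uniform hashing is exactly optimal, for
all $M$ and $N$. Note that $C'_j-1$ is the expected number of occupied bins that
the next ball probes.

\begin{thm}[Geometric mean]\label{thm:geometric}
   For every scheme $\mu$ and all $1\leq N<M$,
   \[
      \prod_{j=1}^{N}\bigl(C'_j(\mu)-1\bigr)\geq\binom MN^{-1},
   \]
   and uniform hashing attains equality.
\end{thm}

Theorem~\ref{thm:geometric} contains Ullman's result that a cheaper insertion
must be preceded by a more expensive one. Theorem~\ref{thm:main} shows that the
later savings can nevertheless outweigh the earlier losses.

The construction is related to an idea of Bogdan, Sauerwald, Stauffer and
Sun~\cite{BSSS13}. In their local search allocation, an additional ball changes
the load of exactly one bin. This discrepancy is handed on by later balls, and it
neither multiplies nor disappears. They use this Lipschitz property to bound the
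influence of a single ball. Open addressing has the same property, and here we
choose the paths along which the discrepancy moves, so we can use it to carry a
message. A ball that searches one half of the table for a long time without
success is evidence that this half has few vacancies. We let such a ball stop in
a small reservoir. Much later, when insertions are more expensive, it causes
exactly one more ball to overflow from the reservoir into the other half. In this
way the table learns about its own state, although the balls are independent and
identically distributed.

\medskip\noindent{\bf Further Related Work.}
The closest recent work is that of Farach-Colton, Krapivin and
Kuszmaul~\cite{FKK24}. Their funnel hashing is a scheme in our sense and
disproves a conjecture of Yao on the cost of the most expensive insertion, but it
does not improve the average $C_N$. Their elastic hashing does improve the
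average, but it lets a ball pass over vacant bins and is therefore not covered
by~\eqref{eq:ullman}. Passing a ball through a sequence of subtables, as we do,
is an idea used in funnel hashing and earlier by Broder and Karlin~\cite{BK90}.

Much of the literature asks how close simple schemes come to uniform hashing.
Double hashing matches it asymptotically~\cite{GS78,LM93}. Hu, Kuszmaul, Liang,
Walzer, Yu and Zhou~\cite{HKLWYZ26} recently showed that quadratic probing has
insertion cost $\varepsilon^{-1-o(1)}$ at load $1-\varepsilon$, and Guo, Pettie
and Wan~\cite{GPW26} proved the bound $\Oh(\varepsilon^{-2})$ for all
fixed-offset schemes. The monotonicity contained in Lemma~\ref{lem:lipschitz}
below also appears in~\cite{HKLWYZ26}.

\section{Basic properties}\label{sec:basic}

We will describe a scheme by a random \emph{list} that contains every bin at
least once, and we will count repeated probes. Keeping only the first occurrence
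of each bin turns the list into a permutation. This changes no placement and adds
no probes, so an upper bound for lists is also an upper bound for schemes.

The first lemma is the analogue of~\cite[Lemmas~2.5 and~2.6]{BSSS13}.

\begin{lem}[Lipschitz property]\label{lem:lipschitz}
   Fix the lists of fewer than $M$ balls, and run a second process in which one
   additional ball is inserted somewhere in the sequence. From then on, the
   occupied set of the second process is that of the first together with one bin
   $z$. The bin $z$ changes only when a ball is placed in $z$ in the first
   process, and it then moves to the next vacant bin on the list of that ball.
\end{lem}
\begin{proof}
   The claim holds just after the additional ball is placed. Suppose that a later
   ball is placed in $w$ in the first process. All bins before $w$ on its list
   are occupied in both processes. If $w\neq z$, the ball is placed in $w$ in
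   both. If $w=z$, it continues in the second process to the next vacant bin,
   which becomes the new $z$.
\end{proof}

We use the following special case, which is a direct count. A \emph{reservoir} is a set
of $\rho$ bins that always appear together, consecutively, on the lists. If it
holds $F\leq\rho$ balls and $Y$ further balls reach it, then
\begin{equation}\label{eq:reservoir}
   \text{exactly $(F+Y-\rho)_+$ of these $Y$ balls pass through it.}
\end{equation}
Thus a discrepancy waits in the reservoir until the reservoir overflows, and then
follows the list of the overflowing ball.

Our lists are built from scans. For $y\in(0,1]$, a \emph{$y$-scan} of a set $A$
gives the bins of $A$ independent uniform labels in $[0,1]$ and lists those with
label at most $y$ in increasing order. The scan \emph{fails} if it contains no
vacant bin, and \emph{succeeds} otherwise. With the convention $0^0=1$, define
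\begin{equation}\label{eq:psi}
   \psi_y(k)=\frac{1-(1-y)^{k+1}}{k+1}
   =\frac{1-(1-y)^{k}}{k+1}+\frac{y(1-y)^k}{k+1}.
\end{equation}

\begin{lem}[Cost of a scan]\label{lem:scan}
   Suppose that $A$ has $b$ bins, $k$ of which are vacant. A $y$-scan of $A$
   fails with probability $(1-y)^k$, and otherwise places the ball in a uniformly
   random vacant bin of $A$. Its expected number of probes is
   \[
      (b-k)\psi_y(k)+1-(1-y)^k
      =\frac{b+1}{k+1}\bigl(1-(1-y)^k\bigr)+\frac{(b-k)\,y(1-y)^k}{k+1}.
   \]
\end{lem}
\begin{proof}
   The first statement is clear. An occupied bin is probed if and only if its
   label is at most $y$ and is smaller than the labels of all vacant bins. This
   has probability $\int_0^y(1-t)^k\,dt=\psi_y(k)$. The second expression follows
   from~\eqref{eq:psi}.
\end{proof}

The next lemma allows us to stop filling a large set when a Poisson number of
vacancies is left. The underlying chain is a classical absorption
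process~\cite{B52}.

\begin{lem}[Short scans]\label{lem:short}
   Starting from $b$ vacant bins, let balls perform independent $y$-scans, and
   discard those that fail. Let $\kappa_j$ be the number of vacant bins at the
   $j$th failure, and put $q=1-y$. Suppose that $b\to\infty$, $y\to0$,
   $yb\to\infty$, and that $g=g(b)$ satisfies $q^g/y\to\lambda\in(0,\infty)$.
   Then $\kappa_g$ converges in distribution to a Poisson variable with mean
   $\lambda$, its second moment stays bounded, and
   \begin{equation}\label{eq:short}
      y\sum_{j=1}^g\Ex{\frac1{\kappa_j+1}}\leq\frac2\lambda+o(1).
   \end{equation}
\end{lem}
\begin{proof}
   The event $\kappa_j=k$ means that there are $a_i\geq0$ failures while $i$ bins
   are vacant, for $k<i\leq b$, with $\sum_i a_i\leq j-1$, and that the rest of
   the first $j$ failures occur while $k$ bins are vacant. For given $(a_i)$ this
   has probability $q^{kj}\prod_{i>k}(1-q^i)\,q^{(i-k)a_i}$. Summing with
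   Lemma~\ref{lem:gauss} gives
   \[
      \Pro{\kappa_j=k}=q^{kj}\prod_{i=k+1}^b(1-q^i)
      \prod_{i=1}^{b-k}\frac{1-q^{j-1+i}}{1-q^i}.
   \]
   Hence, for $0\leq k<b$,
   \begin{equation}\label{eq:ratio}
      \frac{\Pro{\kappa_j=k+1}}{\Pro{\kappa_j=k}}
      =\frac{q^j}{1-q^{k+1}}\cdot\frac{1-q^{b-k}}{1-q^{j-1+b-k}},
   \end{equation}
   and the last factor lies between $1-q^{b-k}$ and $1$.

   Take $j=g$. For fixed $k$, the ratio tends to $\lambda/(k+1)$. For large $b$
   it is at most $1/2$ for all $k\geq3\lambda$. This proves the convergence and
   the moment bound.

   Now take any $j\geq1$. For large $b$ and $k\leq b/2$, the
   ratio~\eqref{eq:ratio} is at least $q^j/(2(k+1)y)$. Therefore
   $\Ex{1/(\kappa_j+1)}\leq2yq^{-j}+2/b$. Since
   $\sum_{j\leq g}q^{-j}\leq q^{-g}/y$ and $yg=\Oh(\log b)$, we
   obtain~\eqref{eq:short}.
\end{proof}

\section{An idealized process}\label{sec:ideal}

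In this section we analyze a process in which different kinds of balls arrive in
consecutive rounds. Section~\ref{sec:scheme} shows that a scheme can imitate it.
Let $K$ be large, and set
\[
   x=\frac8K,\qquad n=K^{0.8},\qquad m=K^{0.7},\qquad\lambda=K^{1.4},\qquad
   \rho=\Bigl\lceil\frac{\ce^{-4}n}{2}+m\Bigr\rceil.
\]
There are two \emph{halves} $A_+$ and $A_-$, with $k_+$ and $k_-$ vacant bins. We
write
\[
   k=k_++k_-\qquad\text{and}\qquad\delta=k_+-k_-.
\]
Initially $k_+$ and $k_-$ are independent Poisson variables with mean
$\lambda/2$. There are also two reservoirs $R_+$ and $R_-$, each consisting of
$\rho$ vacant bins. Round $j$ has $N_j$ balls, where $N_1,\dots,N_4$ are
independent Poisson variables with means
\[
   (\nu_1,\nu_2,\nu_3,\nu_4)=(\lambda-K,\ n,\ 3K/4,\ 4m).
\]
\begin{itemize}
   \item In rounds 1 and 3 the balls are \emph{plain}. A plain ball performs a
   $1$-scan of $A_+\cup A_-$.
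   \item In round 2 the balls are \emph{scouts}. A scout picks a uniformly random
   sign $\sigma$ and performs an $x$-scan of $A_\sigma$. If the scan fails, it
   tries $R_\sigma$.
   \item In round 4 the balls are \emph{followers}. A follower picks a uniformly
   random sign $\sigma$ and tries $R_\sigma$. If $R_\sigma$ is full, it performs
   a $1$-scan of $A_{-\sigma}$.
\end{itemize}
A ball that finds no vacant bin is discarded.

Every scan that is performed receives a \emph{charge}, which depends on the state
just before the scan. A $1$-scan of $A_+\cup A_-$ is charged $2\cdot\ind{k=0}$. A
$y$-scan of $A_\sigma$ is charged
\begin{equation}\label{eq:charge}
   \chi_y(\sigma)=\psi_y(k_\sigma)-\frac{2\bigl(1-(1-y)^{k_\sigma}\bigr)}{k+1}.
\end{equation}
By Lemma~\ref{lem:scan}, when the halves are large, this is the expected cost of
the scan minus what uniform hashing would pay for the same progress, in units of
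the size of a half. All charges lie in $[-2,2]$. Let $\Xi_j$ be the total charge
of round $j$, and let $\Xi=\Xi_1+\dots+\Xi_4$.

The notation $\tO$ hides powers of $\log K$. An event holds with
\emph{overwhelming probability} if its complement has probability $\Oh(K^{-a})$
for every fixed $a$.

\begin{pro}\label{pro:ideal}
   As $K\to\infty$,
   \[
      \Ex{\Xi}=-8\ce^{-4}K^{-1.2}+\tO(K^{-1.3}).
   \]
   Moreover, with overwhelming probability the process ends with both reservoirs
   full and $k\geq K/5$.
\end{pro}

We first explain informally where the saving comes from. The scouts arrive when
$k\approx K$, and each fails with probability about $\ce^{-4}$. A failure wastes
about $8/K^2$. Let $D$ be the number of failures in $A_+$ minus the number in
$A_-$. Failures are more likely in the half with fewer vacancies, so $D$ is
negatively correlated with $\delta$. When the followers arrive we have
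$k\approx K/4$, and the best linear estimate of $\delta$ turns out to be $-D$.
By~\eqref{eq:reservoir}, the reservoirs send about $D$ more followers to $A_-$
than to $A_+$, which removes exactly this estimated imbalance. Doing so saves
about $D^2/k^2$, that is, $16/K^2$ per failure. This is twice the waste.

We now give the proof. Let $k_j$ and $\delta_j$ be the values of $k$ and $\delta$
after round $j$. Let $F_\sigma$ be the number of scouts of sign $\sigma$ whose
scan fails, and $D=F_+-F_-$. Within round 2, the letter $D$ refers to the
failures so far. Let $Y_\sigma$ be the number of followers of sign $\sigma$. Then
$Y_+$ and $Y_-$ are independent Poisson variables with mean $2m$, independent of
the first three rounds.

Every random variable below is bounded by a fixed polynomial in $K$, the initial
value of $k$, and $N_1,\dots,N_4$. All moments of these Poisson variables are
polynomial in $K$. Hence, by the Cauchy--Schwarz inequality, we may take
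expectations of estimates that hold only with overwhelming probability.

We record two exact facts. Given $k_1$, the vacancies after round 1 have
independent uniform signs. This is true initially, and it is preserved when a
uniformly random vacancy is removed. The initial value of $k$ exceeds $N_1$ with
overwhelming probability, so
\begin{equation}\label{eq:delta1}
   \Ex{\delta_1^2}=\Ex{k_1}=K+\Oh(1).
\end{equation}
Next, put $f(u)=(1-x)^u$. A scout of sign $\sigma$ either adds $\sigma$ to $D$,
which happens with probability $f(k_\sigma)$, or subtracts $\sigma$ from
$\delta$. Thus, given the state before a scout, both $D$ and $\delta$ have
expected increment
\begin{equation}\label{eq:beta}
   \beta=\frac{f(k_+)-f(k_-)}{2},\qquad\text{and}\qquad
   |\beta|\leq\frac{x|\delta|}{2}.
\end{equation}

\begin{lem}[Typical behavior]\label{lem:typical}
   The following hold with overwhelming probability.
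   \begin{enumerate}
      \item[(i)] $N_2=n+\tO(K^{0.4})$, $Y_\pm=2m+\tO(K^{0.35})$ and
      $\delta_1=\tO(K^{0.5})$.
      \item[(ii)] Throughout round 2, $k_\pm=K/2+\Oh(K^{0.8})$,
      $\delta=\delta_1+\tO(K^{0.4})$ and $D=\tO(K^{0.4})$.
      \item[(iii)] $F_\pm=\ce^{-4}n/2+\Oh(K^{0.6})$.
      \item[(iv)] $k_3=K/4+\Oh(K^{0.8})$ and $\delta_3=\tO(K^{0.5})$.
   \end{enumerate}
\end{lem}
\begin{proof}
   Lemma~\ref{lem:tails} gives (i), as well as $k_1=K+\tO(K^{0.7})$ and
   $N_3=3K/4+\tO(K^{0.5})$. Round 2 removes at most $N_2=\Oh(K^{0.8})$ vacancies.
   This gives the bounds on $k_\pm$ in (ii) and on $k_3$ in (iv). We note that
   \begin{equation}\label{eq:f}
      f(u)=\ce^{-4}+\Oh(K^{-0.2})\qquad\text{whenever $u=K/2+\Oh(K^{0.8})$.}
   \end{equation}

   Subtracting the running sum of the values $\beta$ from $\delta-\delta_1$, or
   from $D$, leaves a martingale with bounded increments. By Azuma's inequality,
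   both martingales stay within $\tO(K^{0.4})$. Let $\delta^*$ be the maximum of
   $|\delta|$ during round 2. By~\eqref{eq:beta}, the running sum is at most
   $N_2x\delta^*=\Oh(K^{-0.2}\delta^*)$ in absolute value. Hence
   $\delta^*\leq\tO(K^{0.5})+\Oh(K^{-0.2}\delta^*)$, so
   $\delta^*=\tO(K^{0.5})$. The running sum is therefore $\tO(K^{0.3})$, and (ii)
   follows.

   Each scout increases $F_\sigma$ with conditional probability $f(k_\sigma)/2$.
   So (iii) follows from~\eqref{eq:f} and Azuma's inequality.

   Finally, the vacancies after round 3 form a uniformly random $k_3$-subset of
   those after round 2. The bound for sampling without replacement gives
   $\delta_3=\delta_2k_3/k_2+\tO(K^{0.5})$, which completes (iv).
\end{proof}

In particular, with overwhelming probability $k>0$ throughout the first three
rounds, and $\Xi_1=\Xi_3=0$. We next compute the price of scouting.

\begin{lem}[Cost of the scouts]\label{lem:scouts}
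   $\Ex{\Xi_2}=8\ce^{-4}n/K^2+\tO(K^{-1.3})$.
\end{lem}
\begin{proof}
   Given the state before a scout, its expected charge is
   $\bar\chi=(\chi_x(+)+\chi_x(-))/2$. Consider a state satisfying
   Lemma~\ref{lem:typical}(i) and (ii). Put $u=k/2$, so that
   $k_\pm=u\pm\delta/2$, and regard $\psi=\psi_x$ as a function of a real
   variable. In the relevant range, the fourth derivatives of $f$ and $\psi$ are
   $\Oh(K^{-4})$ and $\Oh(K^{-5})$. The odd terms of the Taylor expansion cancel,
   so
   \[
      \bar\chi=\psi(u)-\frac{1-f(u)}{u+1/2}
      +\frac{\delta^2}{8}\left(\psi''(u)+\frac{f''(u)}{u+1/2}\right)
      +\Oh(\delta^4K^{-5}).
   \]
   By~\eqref{eq:psi} and~\eqref{eq:f}, the first two terms add up to
   \[
      \frac{xf(u)}{u+1}-\frac{1-f(u)}{2(u+1/2)(u+1)}
      =\frac{18\ce^{-4}-2}{K^2}+\Oh(K^{-2.2}).
   \]
   Let $\theta=-\ln(1-x)=8/K+\Oh(K^{-2})$. Then $f''=\theta^2f$ and
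   \[
      \psi''(u)=\frac{2(1-f(u+1))}{(u+1)^3}-\frac{2\theta f(u+1)}{(u+1)^2}
      -\frac{\theta^2f(u+1)}{u+1}.
   \]
   Hence the expression in large parentheses equals
   $16(1-5\ce^{-4})/K^3+\Oh(K^{-3.2})$. Since
   $\delta^2=\delta_1^2+\tO(K^{0.9})$, we obtain
   \[
      \bar\chi=\frac{18\ce^{-4}-2}{K^2}
      +\frac{2(1-5\ce^{-4})\,\delta_1^2}{K^3}+\tO(K^{-2.1}).
   \]
   We sum over the $N_2$ scouts and take expectations, using~\eqref{eq:delta1}
   and the independence of $N_2$ and $\delta_1$. The lemma follows because
   $18\ce^{-4}-2+2(1-5\ce^{-4})=8\ce^{-4}$.
\end{proof}

The next lemma measures what the scouts have learned.

\begin{lem}[Correlation]\label{lem:correlation}
   We have
   \[
      \Ex{D^2}=\ce^{-4}n+\tO(K^{0.7})\qquad\text{and}\qquad
      \Ex{\delta_3D}=-\ce^{-4}n+\tO(K^{0.7}).
   \]
\end{lem}
\begin{proof}
   No scout changes both $\delta$ and $D$. Hence, given the state before a scout,
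   the expected increments of $D^2$ and $\delta D$ are exactly
   \[
      2\beta D+\frac{f(k_+)+f(k_-)}{2}\qquad\text{and}\qquad\beta(\delta+D).
   \]
   In a state satisfying Lemma~\ref{lem:typical}(i) and (ii), the mean value
   theorem and~\eqref{eq:f} give
   $\beta=-4\ce^{-4}(1+\Oh(K^{-0.2}))\,\delta/K$. So the two increments are
   \[
      \ce^{-4}+\tO(K^{-0.1})\qquad\text{and}\qquad
      -\frac{4\ce^{-4}\delta_1^2}{K}+\tO(K^{-0.1}).
   \]
   Summing over the scouts and using~\eqref{eq:delta1} yields the first claim and
   $\Ex{\delta_2D}=-4\ce^{-4}n+\tO(K^{0.7})$.

   Given the first two rounds and $N_3$, the expectation of $\delta_3$ is
   $\delta_2k_3/k_2$ (or $0$ if $k_2=0$). With overwhelming probability,
   $k_3/k_2=1/4+\Oh(K^{-0.2})$ and $\delta_2D=\tO(K^{0.9})$. Therefore
   $\Ex{\delta_3D}=\Ex{\delta_2D}/4+\tO(K^{0.7})$.
\end{proof}

\begin{lem}[Saving by the followers]\label{lem:followers}
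   $\Ex{\Xi_4}=-16\ce^{-4}n/K^2+\tO(K^{-1.3})$. With overwhelming probability,
   both reservoirs are full after round 4 and $k_4\geq K/5$.
\end{lem}
\begin{proof}
   Assume the estimates of Lemma~\ref{lem:typical}. Then $F_\sigma<\rho$, so
   $R_\sigma$ holds exactly $F_\sigma$ balls when round 4 starts.
   By~\eqref{eq:reservoir}, the number of followers that pass through $R_\sigma$
   is
   \[
      F_\sigma+Y_\sigma-\rho=m+\Oh(K^{0.6})>0.
   \]
   Each half has $(1+o(1))K/8$ vacancies, so all these followers are placed in
   $A_{-\sigma}$. This proves the second statement. With $D'=Y_+-Y_-$, it also
   shows that
   \begin{equation}\label{eq:delta4}
      k_4=k_3-\Oh(K^{0.7})\qquad\text{and}\qquad\delta_4=\delta_3+D+D'.
   \end{equation}

   A follower placed in $A_\tau$ is charged
   \[
      \frac1{k_\tau+1}-\frac2{k+1}
      =\ln\frac{k_\tau}{k_\tau-1}-2\ln\frac{k}{k-1}+\Oh(K^{-2}).
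   \]
   Up to the error term, this is the amount by which the follower decreases
   $\ln(4k_+k_-/k^2)=\ln(1-\delta^2/k^2)$. There are $\Oh(K^{0.7})$ such
   followers, so
   \[
      \Xi_4=\ln\Bigl(1-\frac{\delta_3^2}{k_3^2}\Bigr)
      -\ln\Bigl(1-\frac{\delta_4^2}{k_4^2}\Bigr)+\Oh(K^{-1.3})
      =\frac{\delta_4^2-\delta_3^2}{k_3^2}+\tO(K^{-1.3}).
   \]
   Here we used $\delta_3,\delta_4=\tO(K^{0.5})$ and
   $k_4^{-2}-k_3^{-2}=\Oh(K^{-2.3})$. Furthermore,
   $\delta_4^2-\delta_3^2=\tO(K^{0.9})$ and $k_3^{-2}=16K^{-2}+\Oh(K^{-2.2})$.
   Together with~\eqref{eq:delta4}, this gives
   \[
      \Xi_4=\frac{16}{K^2}\Bigl(2\delta_3(D+D')+(D+D')^2\Bigr)+\tO(K^{-1.3}).
   \]
   The variable $D'$ is independent of $(\delta_3,D)$, and has mean $0$ and
   variance $4m$. Taking expectations and applying Lemma~\ref{lem:correlation},
   \[
      \Ex{\Xi_4}=\frac{16}{K^2}\bigl(-2\ce^{-4}n+\ce^{-4}n+4m\bigr)
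      +\tO(K^{-1.3}).
   \]
   Since $m/K^2=K^{-1.3}$, the lemma follows.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{pro:ideal}}]
   Add the estimates of Lemmas~\ref{lem:scouts} and~\ref{lem:followers}, and
   recall that $n/K^2=K^{-1.2}$.
\end{proof}

\section{The counterexample}\label{sec:scheme}

We now imitate the idealized process with independent and identically distributed
lists. In this section $K$ is fixed and $M\to\infty$. Implicit constants may
depend on $K$, except where we refer to Proposition~\ref{pro:ideal}.

The rounds are separated by \emph{gates}, which are small sets of bins. While a
gate has a vacant bin, it hides the remainder of every list. The instructions for
each round are placed just before its gate, and they are much more likely to be
present than those for earlier rounds. Set
\[
   x_0=M^{-1/3},\qquad p_j=M^{-(5-j)/20},\qquad
   g_j=\lceil\nu_j/p_j\rceil\qquad(j=1,2,3,4),
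\]
and let $g_0$ be the least integer with $(1-x_0)^{g_0}\leq\lambda x_0$. The table
contains gates $G_0,\dots,G_4$ of sizes $g_0,\dots,g_4$, and reservoirs $R_+,R_-$
of size $\rho$. Their total size is $W=\Oh(M^{1/3}\log M)$. If $M-W$ is odd, we
increase $g_1$, and thus $W$, by one. The remaining bins form the \emph{bulk}
$A=A_+\cup A_-$, where
\[
   |A_+|=|A_-|=B=(M-W)/2.
\]
We keep the notation $k_+,k_-,k$ for the numbers of vacant bins in $A_+,A_-,A$.

The list of a ball is the concatenation
\[
   S,\ G_0,\ Q_1,\ G_1,\ Q_2,\ G_2,\ Q_3,\ G_3,\ Q_4,\ G_4,\ R_+,\ R_-,\ L.
\]
Each gate and reservoir is listed in a fixed order. The block $S$ is an
$x_0$-scan of $A$, and $L$ is a $1$-scan of $A$. The block $Q_j$ is
\emph{present} with probability $p_j$ and is omitted otherwise. When present,
\begin{itemize}
   \item $Q_1$ and $Q_3$ are $1$-scans of $A$;
   \item $Q_2$ is an $x$-scan of $A_\sigma$ followed by $R_\sigma$, for a
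   uniformly random sign $\sigma$;
   \item $Q_4$ is $R_\sigma$ followed by a $1$-scan of $A_{-\sigma}$, for a
   uniformly random sign $\sigma$.
\end{itemize}
All choices are independent, and every list contains every bin.

We insert $M$ balls. The gates fill in the order $G_0,\dots,G_4$. For
$0\leq j\leq4$, \emph{phase $j$} consists of the balls inserted while $G_j$ is
the first gate that is not full. Phase 5 consists of the remaining balls. Let
$\kappa$ be the value of $k$ at the end of phase 0. Let $\Xi^{(M)}$ be the total
charge, as defined in Section~\ref{sec:ideal}, of all scans performed inside the
blocks $Q_1,\dots,Q_4$.

\begin{lem}[Simulation]\label{lem:simulation}
   As $M\to\infty$, we have $\Ex{\Xi^{(M)}}\to\Ex{\Xi}$. The joint law of $k$ and
   the numbers of balls in $R_+,R_-$ at the end of phase 4 converges to the
   corresponding law after round 4. Moreover, $\kappa$ and the number of scans
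   performed inside the blocks $Q_j$ have bounded second moments.
\end{lem}
\begin{proof}
   In phase 0, a ball is placed by $S$ if that scan succeeds, and in $G_0$
   otherwise. So Lemma~\ref{lem:short} applies with $b=2B$, $y=x_0$ and $g=g_0$.
   Given $\kappa$, the vacant bins form a uniformly random $\kappa$-subset of
   $A$. Hence $\Ex{\kappa^2}$ is bounded, and at the end of phase 0 the pair
   $(k_+,k_-)$ converges in distribution to the initial state of the idealized
   process.

   For $1\leq j\leq5$, the number of balls in phases $j,\dots,5$ equals the number
   of vacant bins when phase $j$ starts. It is therefore known before these balls
   draw their lists, and it is at most
   \[
      n_j=\sum_{i=j}^4g_i+2\rho+\kappa.
   \]
   Call a ball of phase $j\geq1$ \emph{stray} if its scan $S$ succeeds, or if
   $Q_i$ is present for some $i<j$. The scan $S$ succeeds with probability at most
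   $x_0\kappa$. Hence the expected number of stray balls is at most
   \[
      x_0\Ex{\kappa n_1}+\sum_{i=1}^4p_i\Ex{n_{i+1}}
      =\Oh(M^{-2/15})+\Oh(M^{-1/20})=o(1).
   \]

   For $1\leq j\leq4$, call a ball of phase $j$ \emph{active} if $Q_j$ is
   present. Phase $j$ has at least $g_j$ and at most $g_j+2\rho+\kappa$ balls. The
   number of active balls among the first $g_j$ is binomial with parameters $g_j$
   and $p_j$, and is independent of the earlier phases. It converges in
   distribution to a Poisson variable with mean $\nu_j$. The expected number of
   further active balls is at most $p_j\Ex{2\rho+\kappa}=o(1)$.

   Consider a ball of phase $j\in\{1,2,3,4\}$ that is not stray. If it is not
   active, it goes to $G_j$. If it is active, it behaves exactly like a ball of
   round $j$, except that it goes to $G_j$ instead of being discarded. A ball of
   phase 5 that is not stray has no block $Q_i$. We can therefore couple the two
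   processes so that, with probability $1-o(1)$, they pass through the same
   values of $k_\pm$ and of the reservoir contents up to the end of phase 4, and
   $\Xi^{(M)}=\Xi$.

   Finally, only balls of phases $j,\dots,5$ reach $Q_j$. Given the earlier
   phases, the number of them with $Q_j$ present is dominated by a binomial
   variable with parameters $n_j$ and $p_j$, and $p_jn_j\leq\Oh(1)+\kappa$. This
   gives the remaining moment bound. As charges lie in $[-2,2]$, the variables
   $\Xi^{(M)}$ are uniformly integrable, and their expectations converge.
\end{proof}

Let $T_N$ be the expected total number of probes made by the first $N$ balls with
these lists. Let $T^*_N=NC^*_N$ be the same quantity for uniform hashing on $M$
bins.

\begin{lem}[Total cost]\label{lem:total}
   As $M\to\infty$,
   \[
      T_M\leq T^*_M+\frac M2\Bigl(\frac4\lambda+\Ex{\Xi}+o(1)\Bigr).
   \]
\end{lem}
\begin{proof}
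   A ball that probes a bin outside the bulk is either placed outside the bulk or
   inserted after phase 0. There are at most $W+\kappa$ such balls, and each makes
   at most $3W$ such probes. So the expected number of probes outside the bulk is
   $o(M)$.

   Define the \emph{overhead} of a scan to be its number of probes, minus
   $(2B+1)/(k+1)$ if it succeeds, where $k$ is taken just before the scan. Exactly
   one scan succeeds for each $k=1,\dots,2B$. Hence the number of probes in the
   bulk equals the sum of all overheads plus
   \[
      \sum_{k=1}^{2B}\frac{2B+1}{k+1}\leq\sum_{k=1}^{M}\frac{M+1}{k+1}=T^*_M.
   \]
   The labels of a scan are independent of everything that happens before it
   starts. By Lemma~\ref{lem:scan}, its conditional expected overhead is at most
   \begin{equation}\label{eq:overhead}
      \frac{2B\,y(1-y)^k}{k+1}\quad\text{for a $y$-scan of $A$},\qquad\quad
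      B\chi_y(\sigma)+1\quad\text{for a $y$-scan of $A_\sigma$}.
   \end{equation}
   We bound the expected sum of the overheads for four groups of scans.

   \emph{The scans $S$ in phase 0.} The first bound in~\eqref{eq:overhead} is
   $2Bx_0/(k+1)$ times the probability that the scan fails. In the notation of
   Lemma~\ref{lem:short}, these scans contribute at most
   \[
      2Bx_0\sum_{j=1}^{g_0}\Ex{\frac1{\kappa_j+1}}
      \leq B\Bigl(\frac4\lambda+o(1)\Bigr).
   \]

   \emph{The scans $S$ after phase 0.} There are $\sum_{i=1}^4g_i+2\rho+\kappa$ of
   them, and each contributes at most $2Bx_0$. The total is
   $\Oh(Bx_0M^{1/5})=o(M)$.

   \emph{The scans inside the blocks $Q_j$.} By~\eqref{eq:overhead}, each
   contributes at most $B$ times its charge, plus one. By
   Lemma~\ref{lem:simulation}, the total is at most $B(\Ex{\Xi}+o(1))$.

   \emph{The scans $L$.} A ball reaches $L$ only if all bins outside the bulk are
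   occupied. Then $k\geq1$, and the expected overhead is zero.

   Since $B=M/2-o(M)$, adding these contributions proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
   Let $K=K_0(s+1)$, where $K_0\geq5$ is a large absolute constant. Let $\eta$ be
   the probability that the idealized process does not end with both reservoirs
   full and $k\geq K/5$. We have $4/\lambda=4K^{-1.4}$, $s\leq K/5$ and
   $8\ce^{-4}>1/8$. So by Proposition~\ref{pro:ideal} we can choose $K_0$ such
   that, for every $s$,
   \begin{equation}\label{eq:choice}
      \frac4\lambda+\Ex{\Xi}+s\eta\leq-\frac18K^{-1.2}.
   \end{equation}

   Fix $1\leq j\leq s$ and consider the ball inserted when exactly $j$ bins are
   vacant. By Lemma~\ref{lem:simulation}, with probability at least $1-\eta-o(1)$
   all these bins lie in the bulk. In that case, with probability $1-o(1)$ the
   scan $S$ of this ball fails and none of its blocks $Q_i$ is present. It then
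   performs $L$, which takes $(2B+1)/(j+1)$ probes in expectation. The expected
   cost of this ball is therefore at least
   \[
      (1-\eta-o(1))\,\frac{M+1}{j+1}\geq\frac{M+1}{j+1}-\frac M2\,(\eta+o(1)).
   \]
   For $M-s\leq N\leq M$, summing over $j\leq M-N$ gives
   \[
      T_M-T_N\geq T^*_M-T^*_N-\frac M2\,(s\eta+o(1)).
   \]
   Combining this with Lemma~\ref{lem:total} and~\eqref{eq:choice}, we get
   $T_N\leq T^*_N-MK^{-1.2}/20$ for all large $M$.

   Let $\mu$ be the scheme obtained by deleting repeated bins from the lists. Then
   \[
      C_N(\mu)\leq\frac{T_N}{N}\leq C^*_N-\frac{K^{-1.2}}{20},
   \]
   which proves the theorem with $c=K_0^{-6/5}/20$.
\end{proof}

\section{Optimality for the geometric mean}\label{sec:geometric}

The proof counts collisions by the bin at which they occur, as in Ullman's
argument~\cite{U72}, and then applies Jensen's inequality.

\begin{proof}[{\bf Proof of Theorem~\ref{thm:geometric}}]
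   Let $V_j$ be the set of occupied bins after $j$ balls, and let $P_j$ be its
   law. For a set $V$ and a bin $i\in V$, let $w(V,i)$ be the probability that all
   bins preceding $i$ in a permutation drawn from $\mu$ belong to $V$. This is the
   probability that a ball probes $i$ when the occupied set is $V$. Hence, for
   $1\leq j<M$,
   \[
      C'_j-1=\sum_{|V|=j}\ \sum_{i\in V}P_j(V)\,w(V,i).
   \]
   The number $w(V,i)$ is also the probability that a ball is placed in $i$ when
   the occupied set is $V\setminus\{i\}$. Keeping only the terms with
   $P_{j-1}(V\setminus\{i\})>0$, we obtain
   \[
      C'_j-1\geq\Ex{\frac{P_j(V_j)}{P_{j-1}(V_{j-1})}}.
   \]
   Let $h_j=-\Ex{\ln P_j(V_j)}$ be the entropy of $V_j$. Jensen's inequality gives
   $\ln(C'_j-1)\geq h_{j-1}-h_j$. We sum over $j=1,\dots,N$ and use $h_0=0$ and
   $h_N\leq\ln\binom MN$ to get the inequality. For uniform hashing,
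   $C'_j-1=j/(M-j+1)$, and the product equals $\binom MN^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A76}
G.~E. Andrews. \emph{The Theory of Partitions}. Addison-Wesley, 1976.

\bibitem{B52}
N.~Blomqvist. On an exhaustion process.
\emph{Skandinavisk Aktuarietidskrift}, 1952.

\bibitem{BSSS13}
P.~Bogdan, T.~Sauerwald, A.~Stauffer and H.~Sun. Balls into bins via local
search. In \emph{Proc.\ SODA}, 2013. arXiv:1207.2125.

\bibitem{BK90}
A.~Z. Broder and A.~R. Karlin. Multilevel adaptive hashing.
In \emph{Proc.\ SODA}, 1990.

\bibitem{FKK24}
M.~Farach-Colton, A.~Krapivin and W.~Kuszmaul. Optimal bounds for open addressing
without reordering. In \emph{Proc.\ FOCS}, 2024.

\bibitem{GS78}
L.~J. Guibas and E.~Szemer\'edi. The analysis of double hashing.
\emph{Journal of Computer and System Sciences}, 16(2):226--274, 1978.

\bibitem{GPW26}
Y.~Guo, S.~Pettie and C.~Wan. A sharp analysis of fixed offset hash tables.
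arXiv:2610.31363, 2026.

\bibitem{H63}
W.~Hoeffding. Probability inequalities for sums of bounded random variables.
\emph{Journal of the American Statistical Association}, 58:13--30, 1963.

\bibitem{HKLWYZ26}
Y.~Hu, W.~Kuszmaul, J.~Liang, S.~Walzer, H.~Yu and R.~Zhou. Quadratic probing
insertions are $\varepsilon^{-(1+o(1))}$ time. arXiv:2608.28512, 2026.

\bibitem{K98}
D.~E. Knuth. \emph{The Art of Computer Programming, Volume 3: Sorting and
Searching}. Second edition, Addison-Wesley, 1998.

\bibitem{LM93}
G.~S. Lueker and M.~Molodowitch. More analysis of double hashing.
\emph{Combinatorica}, 13(1):83--96, 1993.

\bibitem{P57}
W.~W. Peterson. Addressing for random-access storage.
\emph{IBM Journal of Research and Development}, 1(2):130--146, 1957.

\bibitem{U72}
J.~D. Ullman. A note on the efficiency of hashing functions.
\emph{Journal of the ACM}, 19(3):569--575, 1972.

\bibitem{Y85}
A.~C. Yao. Uniform hashing is optimal.
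\emph{Journal of the ACM}, 32(3):687--693, 1985.

\end{thebibliography}

\appendix
\section{Standard technical results}

\begin{lem}[Tail bounds; see \cite{H63} for (b) and (c)]\label{lem:tails}
   Let $t>0$.
   \begin{enumerate}
      \item[(a)] If $X$ is Poisson with mean $\nu$, then
      $\Pro{|X-\nu|\geq t}\leq2\exp\bigl(-t^2/(2\nu+2t)\bigr)$.
      \item[(b)] (Azuma's inequality.) If $X_0,\dots,X_j$ is a martingale whose
      increments are at most $a$ in absolute value, then
      $\Pro{\max_i|X_i-X_0|\geq t}\leq2\exp\bigl(-t^2/(2a^2j)\bigr)$.
      \item[(c)] If $X$ is the sum of $j$ values sampled uniformly, with or
      without replacement, from a finite collection of numbers in $[-1,1]$, then
      $\Pro{|X-\Ex{X}|\geq t}\leq2\exp\bigl(-t^2/(2j)\bigr)$.
   \end{enumerate}
\end{lem}

\begin{lem}[{Gaussian binomial coefficients~\cite[Theorem~3.1]{A76}}]
\label{lem:gauss}
   For integers $r,d\geq0$ and $0<q<1$,
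   \[
      \sum_{\substack{a_1,\dots,a_d\geq0\\ a_1+\dots+a_d\leq r}}
      q^{a_1+2a_2+\dots+da_d}=\prod_{i=1}^d\frac{1-q^{r+i}}{1-q^i}.
   \]
\end{lem}

\end{document}
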